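\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\de}{\partial}
\newcommand{\D}{\nabla}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\g}{\mathfrak{g}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title[Energy identities for wave maps into surfaces]{Neck estimates and energy identities for wave maps into arbitrary closed surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the time-like energy of a wave map from $\R^{1+2}$ into an arbitrary closed Riemannian surface is quantised. Along a sequence of times tending to a singularity, or to infinity, the map splits strictly inside the light cone into finitely many Lorentz-transformed harmonic spheres and an error whose energy tends to zero. No symmetry of the map or of the target is assumed. Such a result was known for round spheres, by a theorem of Grinis. In place of the conservation laws of the round metric we use the Hopf differential.
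\end{abstract}

\maketitle

\section{Introduction}
Wave maps are the hyperbolic counterpart of harmonic maps. Given a closed Riemannian manifold $N\subset\R^d$, they are the critical points $\phi:\R^{1+2}\to N$ of $\int |\D\phi|^2-|\phi_t|^2$, and they solve
\begin{equation}\label{wm}
\Box\phi:=\Delta\phi-\phi_{tt}=\mathrm{II}(\phi)(\de^\alpha\phi,\de_\alpha\phi),
\end{equation}
where $\mathrm{II}$ is the second fundamental form of $N$. In two space dimensions the energy
\[
E(t;U)=\int_U|\de\phi(t)|^2dx,\qquad |\de\phi|^2=|\phi_t|^2+|\D\phi|^2,
\]
is scale invariant. Smooth solutions with small energy are global \cite{Tao,Ta}, whereas large ones may blow up \cite{KST,RR}. Sterbenz and Tataru \cite{ST1,ST2} showed, for every $N$, that a solution which blows up or fails to scatter concentrates at least one Lorentz-transformed harmonic sphere. The soliton resolution conjecture predicts that such solitons carry all the energy which is not radiated.

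For equivariant maps into the round two-sphere the conjecture is a theorem of Jendrej and Lawrie \cite{JL}, and towers of several solitons do occur \cite{HK}. Without symmetry of the map, Grinis \cite{G} proved the resolution strictly inside the light cone, along a sequence of times, when $N$ is a round sphere. His theorem is an ingredient of the classification of blow-up near the ground state by Duyckaerts, Jia, Kenig and Merle \cite{DJKM}. Following Lin and Rivi\`ere \cite{LR}, his proof rests on a compensation estimate coming from the Noether currents of the sphere. To our knowledge the corresponding statement has remained open when the target has harmonic spheres but no symmetry, even for a perturbation of the round metric on $S^2$.

Here we prove it for every two-dimensional target, with no restriction on the energy.

The difficulty lies in the necks between the bubbles. If $\gamma$ is a unit speed geodesic, then $\gamma(a\log|x|)$ is a static solution on $\{\lambda<|x|<1\}$ with energy $2\pi a^2|\log\lambda|$. This need not be small when $a$ is small, and estimates for the angular derivative, such as those of Laurain and Rivi\`ere \cite{LaR}, do not detect it. In the elliptic theory, Lamm and Sharp \cite{LS} passed from spheres to general targets by bounding the missing radial derivative on a neck by the Hopf differential, and by using the bubble decomposition as a covering to get estimates that do not depend on the scales of concentration. We take over both parts of this idea. (For the elliptic energy identity in higher dimensions see \cite{NV}.)

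The Hopf differential $\Phi=\la\phi_z,\phi_z\ra$ of a wave map satisfies
\begin{equation}\label{hopf}
2\de_{\bar z}\Phi=\de_t\la\phi_t,\phi_z\ra-\tfrac12\de_z|\phi_t|^2 .
\end{equation}
The Pohozaev identity obtained from \eqref{hopf} only compares $a^2$ with the kinetic energy $K$ enclosed by the neck, and this is just too weak to make the neck energy vanish. We use \eqref{hopf} differently. For a two-dimensional target $\Phi$ is the product of the two complex derivatives of $\phi$, and we show that locally one of them is $O(K^{0.275})$. The currents of the \emph{conformal} vector fields of $N$ are then conserved up to an error $O(K^{0.55})$ at each scale. An induction on the energy, with a stopping time argument that follows the bubbles through all smaller scales, sums these errors and bounds the total flux by $K^{0.51}$. Finally, in suitable Lorentz frames $K$ is essentially summable over dyadic scales, so the gain over the exponent $\frac12$ is enough.

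The paper is arranged as follows. Section 2 contains the statements. In Section 3 we prove the local estimates, including those for the Hopf differential. Section 4 gives the flux estimate and the neck estimate. The energy identity for sequences is proved in Section 5 and applied to the light cone in Section 6. The bubbling construction is recalled in the appendix.

\section{Results}
For $v\in\R^2$ with $|v|<1$, a \emph{$v$-profile} is a smooth map $\omega$ into $N$ such that $\omega(x-vt)$ solves \eqref{wm}. A \emph{$v$-soliton} is a non-constant $v$-profile on $\R^2$ with finite energy. After a linear change of variables it is a harmonic sphere. Given points $x_{j,n}$ and scales $\lambda_{j,n}$ we write $\omega_{j,n}=\omega_j((\cdot-x_{j,n})/\lambda_{j,n})$, and we always require
\begin{equation}\label{orth}
\frac{\lambda_{i,n}}{\lambda_{j,n}}+\frac{\lambda_{j,n}}{\lambda_{i,n}}+\frac{|x_{i,n}-x_{j,n}|}{\lambda_{i,n}+\lambda_{j,n}}\to\infty\qquad(i\neq j).
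\end{equation}
In our main theorem a singularity is placed at the origin and time is reversed.

\begin{theorem}\label{main}
Let $N$ be a closed connected Riemannian surface, and let $I=(0,1]$ or $I=[1,\infty)$. Let $\phi$ be a smooth wave map into $N$ on $\{t\in I,\ |x|\le t\}$ with $\sup_IE(t;B_t)<\infty$. Then there are times $t_n\to0$, respectively $t_n\to\infty$, finitely many $v_j$-solitons $\omega_j$, and parameters satisfying \eqref{orth}, $x_{j,n}/t_n\to v_j$ and $\lambda_{j,n}/t_n\to0$, such that for every $b<1$
\[
\Big\|(\phi_t,\D\phi)(t_n)-\sum_j(-v_j\cdot\D\omega_{j,n},\D\omega_{j,n})\Big\|_{L^2(B_{bt_n})}\to0 .
\]
\end{theorem}

\begin{remark}
\begin{itemize}
\item[1)] Solitons exist only if the universal cover $\tilde N$ is a sphere. Harmonic spheres in $\tilde N$ are holomorphic or antiholomorphic. Hence, for $\max|v_j|<b<1$ and with positive integers $d_j$,
\[
\lim_{n\to\infty}E(t_n;B_{bt_n})=2\,\mathrm{Area}(\tilde N)\sum_j\frac{d_j}{\sqrt{1-|v_j|^2}} .
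\]
\item[2)] As in \cite{G}, the theorem concerns a sequence of times and does not exclude concentration of energy at the null boundary. The problem for general targets of dimension at least three remains open.
\end{itemize}
\end{remark}

Theorem \ref{main} follows from an energy identity for sequences which become stationary in a time-like direction.

\begin{theorem}\label{local}
Let $N$ be as above, $|v|<1$ and $X=\de_t+v\cdot\D$. Let $\phi_n$ be smooth wave maps on $\{|t|\le2,\ |x-vt|\le2\}$ with energy at most $\Lambda$ on each time slice and $\|X\phi_n\|_{L^2}\to0$. For every $\eta>0$ there are sets $\mathcal T_n\subset(-1,1)$, of measure at least $2-\eta$ for large $n$, with the following property. If $t_n\in\mathcal T_n$, then along a subsequence there are a $v$-profile $\omega_0$ and finitely many $v$-solitons $\omega_j$, with $\lambda_{j,n}\to0$ and \eqref{orth}, such that
\[
\|X\phi_n(t_n)\|_{L^2}+\Big\|\D\phi_n(t_n,vt_n+\cdot)-\D\omega_0-\sum_{j\ge1}\D\omega_{j,n}\Big\|_{L^2(B_1)}\to0 .
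\]
\end{theorem}

Both results depend on an estimate for a single annulus. Write $A_r(\lambda)=\{r/\lambda<|x|<\lambda r\}$. For $z=(t_0,x_0)$ let $C_s(z)=\{|t-t_0|<s,\ |x-x_0|<s\}$, and let $C_s=C_s(0)$. For a wave map on $C_2$ we put
\[
K(z,r)=r+\sup_{s\ge r}\frac1s\int_{C_s(z)\cap C_2}|\phi_t|^2 .
\]

\begin{theorem}\label{neck}
Let $N$ be diffeomorphic to $S^2$ or $\R P^2$, let $\lambda\ge16$, and let $L\ge L_1(\lambda)$ be large. For every $\Lambda$ there are $\eps_0>0$ and $C<\infty$ with the following property. If $\phi$ is a smooth wave map on $\overline{C_2}$ with $E(t;B_2)\le\Lambda$ for all $t$, if $r\le1/(2L)$, and if $E(0;A_r(L))\le\eps_0/2$, then
\begin{align*}
E(0;A_r(\lambda))^{\frac12}\le{}&L^{-\frac12}E(0;A_r(L))^{\frac12}+CK(0,r)^{0.51}\\
&+C\Big(\frac1r\int_{-r}^r\int_{A_r(L)}|\phi_t|^2\Big)^{\frac12}+\frac C{r^2}\int_{C_{2r}}|\phi_t| .
\end{align*}
\end{theorem}

Apart from the energy bound, nothing is assumed about the bubbles inside the annulus.

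\section{Supporting results}
In this section and the next, $\phi$ is a smooth wave map on $\overline{C_2}$ with $E(t;B_2)\le\Lambda$. By lifting it we may assume that $N$ is $S^2$ with an arbitrary metric. Constants implied by $\lesssim$ depend on $N$, $\Lambda$ and $L$, and $\eps_0$ is small in terms of these. For a disc $D=B_r(x_0)$ we write $\lambda D=B_{\lambda r}(x_0)$ and $A_D(\lambda)=x_0+A_r(\lambda)$. Note that $K(z',r')\lesssim K(z,r)$ if $|z-z'|\lesssim r\sim r'$.

\subsection{Wave maps with small energy}
The identity $\de_t|\de\phi|^2=2\dv\la\phi_t,\D\phi\ra$ gives finite speed of propagation of the energy. For $\zeta=\zeta(x)$ it also gives
\begin{equation}\label{slow}
\Big|\frac d{dt}\int\zeta|\de\phi|^2dx\Big|\lesssim\|\D\zeta\|_\infty\|\phi_t(t)\|_{L^2(\supp\zeta)} .
\end{equation}
We need two facts from the small data theory.

\begin{theorem}[Tataru, Sterbenz--Tataru]\label{small}
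For every closed $N$ there is $\eps_*>0$ such that the following hold.
\begin{itemize}
\item[(a)] \cite{Ta,ST1} Smooth data which are constant outside a compact set and have energy $e^2\le\eps_*$ generate a global smooth wave map. Its Littlewood--Paley pieces satisfy $\|P_k\phi\|_{L^6_tL^\infty_x}\le C2^{-k/6}e$.
\item[(b)] \cite[Proposition 5.1]{ST2} Suppose that smooth wave maps $\phi_n$ on a cylinder have energy at most $\eps_*$ on each slice, and that $\|X\phi_n\|_{L^2}\to0$ for a smooth time-like field $X$. Then a subsequence converges strongly in $H^1_{loc}$ to a wave map annihilated by $X$.
\end{itemize}
\end{theorem}

Part (a) can be localised. If $E(t_0;B_{4s}(x_0))=e^2\le2\eps_0$, then there is $p\in N$ with
\begin{equation}\label{str}
\int_{t_0-s}^{t_0+s}\|\phi(t)-p\|_{L^\infty(B_s(x_0))}dt\lesssim se .
\end{equation}
Indeed, take $s=1$. On some circle of radius between $2$ and $3$ the data have $H^1$ seminorm $O(e)$, so they extend beyond it with energy $O(e^2)$. Now sum (a) over $k>0$ and use $\|\de P_{\le0}\phi\|_\infty\lesssim e$.

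We shall also use the inequality
\begin{equation}\label{hardy}
\sum_{j\in\mathbb Z}\sup_x2^{2j/3}\|g\|^2_{L^{3/2}(B_{2^{-j}}(x))}\le C\|g\|^2_{L^2(\R^2)},
\end{equation}
which is Hardy's inequality in $L^{4/3}$ for the decreasing rearrangement of $|g|^{3/2}$.

In the next two lemmas $U(\lambda)$ stands either always for $\lambda D$ or always for $A_D(\lambda)$, where $D=B_r(x_0)$. Fix an integer $m\ge2$ with the following property for all $s\ge4$. Seen from any point of $U(s)$, the harmonic measure of $U(s^m)$ is at least $0.99$ times the rotation invariant probability measure giving equal mass to the boundary circles. Put $s_0=4$, $s_{i+1}=2s_i^m$ and $L_0=16s_3$. We take $L$ much larger than $L_0$. In both lemmas we assume
\begin{equation}\label{hyp}
(t_0,x_0)\in C_{3/2},\qquad E(t_0;U(L_0))\le\eps_0,\qquad K((t_0,x_0),r)\le\delta^2,
\end{equation}
and we rescale so that $(t_0,x_0)=0$ and $r=1$. Thus $\int_{C_s}|\phi_t|^2\le\delta^2s$ for $1\le s\le\delta^{-2}/2$.

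\begin{lemma}\label{approx}
Let $\delta$ be small and $T=\delta^{-1/4}$. There is a harmonic map $u:U(L_0/8)\to N$, with energy $O(\eps_0)$ and image of diameter $O(\eps_0^{1/2})$, such that
\[
\|\phi(t)-u\|_{H^1(U(s_3))}+\|\phi_t(t)\|_{L^2(U(s_3))}\lesssim\delta^{3/4}\qquad\text{for }|t|\le T.
\]
\end{lemma}

\begin{proof}
Put $\eps=\eps_0^{1/2}$. By \eqref{slow}, $E(t;U(L_0/2))\le2\eps_0$ for $|t|\le3T$. By Fubini's theorem we can choose $V=U(s)$, with $L_0/8<s<L_0/4$ and $d=\mathrm{dist}(\cdot,\de V)$, such that
\[
\int_{\de V}|\D\phi(0)|^2\lesssim\eps^2,\qquad\int_{-3T}^{3T}\Big(\int_{\de V}|\phi_t|^2+\int_Vd^{-\frac12}|\phi_t|^2\Big)dt\lesssim T\delta^2 .
\]
Then $\phi(0)$ maps $\de V$ into a geodesic ball of radius $O(\eps)$. Let $u$ be the energy minimising harmonic map into this ball with the same boundary values \cite{HKW}. It has energy $O(\eps^2)$, and $d|\D u|\lesssim\eps$. For $\psi=\phi-u$ and $|t|\le3T$ we have
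\begin{gather}
\|\psi(t)\|_{L^2(\de V)}+\|d^{-\frac14}(\psi(t)-\psi(0))\|_{L^2(V)}\lesssim T\delta,\label{a1}\\
|\Box\psi|\lesssim|\de\psi|^2+|\D u||\de\psi|+|\D u|^2|\psi| .\label{a2}
\end{gather}

We use a relative energy, as in \cite{Str}. Since $\Box\phi\perp\phi_t$,
\[
\de_t\big(\tfrac12|\de\psi|^2-\la\Delta u,\psi\ra\big)=\dv\la\psi_t,\D\psi\ra ,
\]
and $|\la\Delta u,\psi\ra|\lesssim|\D u|^2|\psi|^2$ because $\Delta u$ is normal to $N$. So for $z=(t_1,x_1)$ with $|t_1|\le2T$ and $s=d(x_1)/10$,
\begin{equation}\label{a3}
\sup_{|t-t_1|<s/2}\int_{B_{s/2}(x_1)}|\de\psi|^2\lesssim\frac1s\int_{C_s(z)}\big(|\de\psi|^2+s^{-2}|\psi|^2\big).
\end{equation}
Let $c$ be the mean of $\psi$ on $C_s(z)$, and test \eqref{a2} with $\zeta^2(\psi-c)$, where $\zeta$ is a cut-off in $C_{s/2}(z)$. By \eqref{str}, $\|\psi-c\|_{L^1_tL^\infty_x}\lesssim\eps s$, so the cubic term is controlled by \eqref{a3}. We obtain
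\[
\int_{C_{s/4}(z)}|\de\psi|^2\lesssim\eps\int_{C_s(z)}|\de\psi|^2+\int_{C_s(z)}\big(|\phi_t|^2+s^{-2}|\psi|^2\big).
\]
Fix $|t_2|\le T$. Sum this over a Whitney cover of $[-2T,2T]\times V$ with the weight $e^{-|t-t_2|}d^{3/2}$, and absorb the first term on the right. The two ends in time contribute $O(e^{-T})$. With $Z=\|d^{-1/4}\psi(0)\|_{L^2(V)}$ and \eqref{a1} this gives
\begin{equation}\label{a4}
\int_{-2T}^{2T}\int_Ve^{-|t-t_2|}d^{\frac32}|\de\psi|^2\lesssim(Z+T\delta)^2 .
\end{equation}

It remains to bound $Z$. Let $\bar\psi=\int\eta\psi\,dt$, where $\eta$ is a smooth probability density on $(-1,1)$. Then $\Delta\bar\psi=\int(\eta\Box\psi-\eta'\phi_t)dt$. By \eqref{a1}, \eqref{a2}, \eqref{a4} and the Cauchy--Schwarz inequality,
\[
\int_Vd^{\frac34}|\Delta\bar\psi|\lesssim\delta+\eps(Z+T\delta).
\]
The Green function of $V$ satisfies $G(x,y)\lesssim\log(1+d(x)d(y)|x-y|^{-2})$, whence $\|d^{-1/4}G(\cdot,y)\|_{L^2}\lesssim d(y)^{3/4}$. The harmonic extension $h$ of boundary data $b$ satisfies $\|d^{-1/4}h\|_{L^2(V)}\lesssim\|b\|_{L^2(\de V)}$. Together with \eqref{a1} this yields $Z\lesssim T\delta+\eps Z$, and so $Z\lesssim T\delta=\delta^{3/4}$. The lemma now follows from \eqref{a1}, \eqref{a3} and \eqref{a4}.
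\end{proof}

\subsection{The Hopf differential and the two complex derivatives}
Let $\perp$ denote rotation by $\pi/2$ in $TN$, and let $\Jac=\la\phi_1^\perp,\phi_2\ra$. For $\sigma=\pm1$ put
\[
\xi^\sigma=(\phi_1+\sigma\phi_2^\perp,\ \phi_2-\sigma\phi_1^\perp),\qquad\text{so that}\qquad\tfrac12|\xi^\sigma|^2=|\D\phi|^2-2\sigma\Jac .
\]
Holomorphic maps have $\xi^+=0$, antiholomorphic maps have $\xi^-=0$, and $\xi^++\xi^-=2\D\phi$. This splitting is also the basis of Topping's quantisation estimate \cite{To} for almost harmonic maps into the round sphere.

\begin{lemma}\label{type}
Under \eqref{hyp},
$\ \|\phi_t(t_0)\|_{L^2(U(4))}+\min_\sigma\|\xi^\sigma(t_0)\|_{L^2(U(4))}\lesssim\delta^{0.55}$.
\end{lemma}

\begin{proof}
We may assume that $\delta$ is small. Take $u$ and $T$ from Lemma \ref{approx}. Let $g$ be a radial mollifier of small fixed radius centred in $U(s_3)$, and let $\eta_T=T^{-1}\eta(t/T)$ with $\eta$ as above. We test \eqref{hopf} with $\eta_T\,(g*\frac1{\pi z})$, cut off at $|x|\sim\delta^{-1}$. The cut-off costs $O(\delta^2)$. The mean of $\int_{B_s}|\phi_t|^2$ over $|t|<T$ is $O(\delta^2(1+s/T))$. Summing over dyadic $s\ge1$, we find
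\[
\Big|\iint\eta_T\,g\,\Phi\Big|\lesssim\delta^2+\sum_s\Big(\frac{\delta(1+s/T)^{1/2}}{Ts}+\frac{\delta^2(1+s/T)}{s^2}\Big)\lesssim\delta^{\frac54}.
\]
The Hopf differential $\Phi_u$ of $u$ is holomorphic. The mean value property and Lemma \ref{approx} therefore give, for $i=0,1,2$,
\begin{equation}\label{h1}
\sup_{U(s_i^m)}|\Phi_u|\lesssim\delta^{\frac54}+\delta^{\frac34}\sup_{U(s_{i+1})}|\D u| .
\end{equation}

In a conformal chart of $N$ we have $u_{z\bar z}+\Gamma(u)u_zu_{\bar z}=0$. By the similarity principle there are holomorphic functions $f_\pm$ on $U(s_3)$ with $|f_\pm|\le1$, $|f_\pm|\sim|\xi^\pm(u)|$ and $|f_+f_-|\sim|\Phi_u|$. The functions $\log|f_\pm|$ are subharmonic and non-positive. The choice of $m$ thus gives
\begin{equation}\label{h2}
\sup_{U(s_i)}|f_+|\cdot\sup_{U(s_i)}|f_-|\le\Big(\sup_{U(s_i^m)}|f_+f_-|\Big)^{0.99}.
\end{equation}
Suppose that $\sup_{U(4)}|f_\pm|\ge\delta^{0.55}$ for both signs. For $i=2$, \eqref{h1} and \eqref{h2} give $|\D u|\lesssim\delta^{0.19}$ on $U(s_2)$. For $i=1$ they then give $|\D u|\lesssim\delta^{0.38}$ on $U(s_1)$. For $i=0$ they give $\delta^{1.1}\lesssim\delta^{1.11}$, which is false for small $\delta$. Hence one of $\xi^\pm(u)$ is $O(\delta^{0.55})$ on $U(4)$, and Lemma \ref{approx} transfers this to $\phi$.
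\end{proof}

\subsection{The flux of a conformal vector field}
Let $\g$ be the six-dimensional space of conformal vector fields on $N$, with a fixed Euclidean norm. For $Y\in\g$ we have $\D_VY=f_YV+g_YV^\perp$ with $f_Y=\frac12\dv Y$. In particular $f_Y\,\mathrm{vol}_N$ is an exact form. From \eqref{wm} we get, for either sign,
\begin{equation}\label{current}
\dv\la\xi^\sigma,Y(\phi)\ra-\de_t\la\phi_t,Y(\phi)\ra=f_Y(\phi)\big(\tfrac12|\xi^\sigma|^2-|\phi_t|^2\big).
\end{equation}
The terms containing $\sigma$ balance separately on each time slice.

Let $\pi_pY$ be the element of $\g$ of least norm which equals $Y(p)$ at $p$ and has vanishing covariant derivative there. The projection $\pi_p$ depends smoothly on $p$. If $Y=\pi_pY$, then $f_Y(p)=0$ and
\begin{equation}\label{proj}
|Y|\sim|Y(p)|,\quad|\pi_{p'}Y-Y|\lesssim|p-p'||Y|,\quad|Y(p')|\le(1+C|p-p'|^2)|Y(p)| .
\end{equation}

For a disc $D$ let $\chi_D$ be the rescaling of a fixed radial cut-off, equal to $1$ on $D$, zero outside $2D$, and strictly between $0$ and $1$ otherwise. Let $\sigma(t,D)$ be the sign which minimises $\|\xi^\sigma(t)\|_{L^2(A_D(4))}$, with $+$ chosen in case of equality. Define a linear form $F(t,D)$ on $\g$ by
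\[
F(t,D)Y=\int\chi_D\,f_Y(\phi)\big(|\D\phi|^2-2\sigma(t,D)\Jac-|\phi_t|^2\big)dx .
\]
It is almost additive.

\begin{lemma}\label{add}
Let $D=B_r(x_0)$ with $(t,x_0)\in\overline{C_1}$, and let $D_a$ be finitely many discs, possibly none, whose closed doubles are disjoint and lie in $D$. Put $\chi=\chi_D-\sum\chi_{D_a}$. Let $s\ge r/q$ be at most $1/20$ of the radius of $D$ and of each $D_a$. Suppose that $K((t,x_0),r)\le\delta^2$, and that at time $t$ each of the sets $A_D(L_0)$, $A_{D_a}(L_0)$ and $B_{L_0s}(x)$, $x\in\supp\chi$, has energy at most $\eps_0$. Then
\[
\Big|F(t,D)-\sum_aF(t,D_a)\Big|\lesssim_q\delta^{1.1}.
\]
\end{lemma}

\begin{proof}
We may assume that $\delta$ is small. Rescale to $r=1$ and let $|Y|=1$. Cover $\supp\chi$ by $O_q(1)$ discs $B_b$ of radius $s$ centred on it, and take a subordinate partition of unity $\zeta_b$. Lemma \ref{type} gives signs $\sigma_b$ with $\|\xi^{\sigma_b}\|_{L^2(4B_b)}+\|\phi_t\|_{L^2(4B_b)}\lesssim_q\delta^{0.55}$. It gives the same bound on $A_D(4)$ and $A_{D_a}(4)$ for the signs $\sigma=\sigma(t,D)$ and $\sigma_a=\sigma(t,D_a)$. The difference to be estimated, applied to $Y$, equals
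\[
\sum_b\int\chi\zeta_bf_Y\big(\tfrac12|\xi^{\sigma_b}|^2-|\phi_t|^2\big)+2\int\theta f_Y\Jac,\qquad
\theta=\chi\sum_b\sigma_b\zeta_b-\sigma\chi_D+\sum_a\sigma_a\chi_{D_a}.
\]
The first sum is $O_q(\delta^{1.1})$. Write $f_Y\mathrm{vol}_N=d\beta$, and extend $\beta$ to $\R^d$. Then $\int\theta f_Y\Jac=-\int d\theta\wedge\phi^*\beta$.

The form $d\theta$ vanishes outside $\supp\chi$. It also vanishes at $x$ if all the discs $B_b$ and closed collars $\overline{2D}\setminus D$, $\overline{2D_a}\setminus D_a$ which contain $x$ have the same sign. So $d\theta$ is compactly supported in the union $W$ of those $B_b$ which meet a disc or collar of the opposite sign. For these discs both $\xi^+$ and $\xi^-$, and hence $\D\phi$, are $O_q(\delta^{0.55})$ in $L^2(2B_b)$.

By the Poincar\'e inequality, on each component $W'$ of $W$ there is a constant $p$ with $\|\phi-p\|_{L^2(W')}\lesssim_q\delta^{0.55}$. The restriction of $d\theta$ to $W'$ is closed and compactly supported, so $\int_{W'}d\theta\wedge\beta(p)d\phi=0$. What remains is bounded by $C_q\int_{W'}|\phi-p||\D\phi|\lesssim_q\delta^{1.1}$.
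\end{proof}

We now average in time. A \emph{cell} is a pair $Q=(t_0,D)$, where $D=B_r(x_0)$, $r\le1/(2L)$ and $|(t_0,x_0)|+r\le1$. Put
\[
I_Q=(t_0-L^{-5}r,\,t_0+L^{-5}r),\qquad K(Q)=K((t_0,x_0),r).
\]
Let $\eta_Q$ be the symmetric tent function on $I_Q$ with integral one. The \emph{flux} of $Q$ is $F_Q=\int\eta_Q(t)F(t,D)\,dt$. By \eqref{current},
\begin{equation}\label{div}
F_QY=-\iint\eta_Q\,\D\chi_D\cdot\la\xi^{\sigma(t,D)},Y(\phi)\ra+\iint\eta_Q'\,\chi_D\la\phi_t,Y(\phi)\ra .
\end{equation}
We call $Q$ \emph{admissible} if $E(t_0;A_D(L))\le\eps_0/2$. For admissible cells, \eqref{div} and Lemma \ref{type} give the preliminary bound
\begin{equation}\label{crude}
|F_Q|\lesssim K(Q)^{0.275}.
\end{equation}

\subsection{Decay on annuli}
The next lemma is of three-circle type, compare \cite{QT}. The flux accounts for the logarithmic mode. Let
\[
k(Q)^2=\fint_{I_Q}\int_{A_D(L/2)}|\phi_t|^2+\Big(\fint_{I_Q}\frac1r\int_{2D}|\phi_t|\Big)^2 .
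\]

\begin{lemma}\label{three}
Let $\lambda\ge16$ and $L\ge L_1(\lambda)$. If $e^2=E(t_1;A_D(L))\le\eps_0$ for some $t_1\in I_Q$, then
\[
\sup_{t\in I_Q}E(t;A_D(\lambda))^{\frac12}\le L^{-\frac12}e+C\big(|F_Q|+k(Q)\big).
\]
\end{lemma}

\begin{proof}
Rescale so that $D=B_1$. Here $C_\lambda$ denotes constants independent of $L$. For $t\in I_Q$ the energy in $A_D(L/2)$ is at most $e^2$. By \eqref{str} there is $p\in N$ with $\fint_{I_Q}\|\phi-p\|_{L^\infty(A_D(L/4))}\lesssim e$.

Let $w=\int\eta_Q\phi\,dt$ and $\rho=k(Q)+e^2$. By \eqref{wm}, $\|\Delta w\|_{L^1(A_D(L/2))}\lesssim\min(\rho,e)$. So $w$ differs from a harmonic function $w_0$ by $O(\min(\rho,e))$ in $W^{1,3/2}(A_D(L/2))$. Expanding $w_0$ in a Fourier series gives
\[
|w_0-c-a\log|x||\le C_\lambda L^{-1}e+C\rho\quad\text{on }A_D(4\lambda),
\]
where $|c-p|\lesssim e$ and $2\pi a=-\int\D\chi_D\cdot\D w+O(\rho)$.

The component of the last integral normal to $T_pN$ is $O(e^2)$. For its tangential component we use \eqref{div} and freeze the coefficients at $p$, with an error $O(e^2)$. The frozen term containing $\sigma$ integrates to zero, so $F_QY=2\pi\la a,Y(p)\ra+O(\rho|Y|)$. Hence $|a|\lesssim|F_Q|+\rho$, and
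\[
\Big(\int\eta_Q\int_{A_D(4\lambda)}|\phi-c|^2\Big)^{\frac12}\le C_\lambda L^{-1}e+C(|F_Q|+\rho).
\]
Now test \eqref{wm} with $\eta_Q\zeta^2(\phi-c)$, where $\zeta=1$ on $A_D(2\lambda)$ and $\supp\zeta\subset A_D(4\lambda)$. The nonlinear term is $O(e^3)$, and the terms with $\phi_t$ are $O(k(Q)^2+k(Q)e)$. Therefore
\[
\Big(\int\eta_QE(t;A_D(2\lambda))\,dt\Big)^{\frac12}\le C_\lambda L^{-1}e+C\big(|F_Q|+k(Q)+e^{\frac32}\big).
\]
The claim follows by finite speed of propagation if $L$ is large and $\eps_0$ is small.
\end{proof}

\section{Proof of the neck estimate}
Theorem \ref{neck} follows at once from Lemma \ref{three} and the following improvement of \eqref{crude}.

\begin{prop}\label{flux}
Every admissible cell satisfies $|F_Q|\lesssim K(Q)^{0.51}$.
\end{prop}

\begin{proof}
Let $\Theta(E_*)$ be the supremum of $|F_Q|/K(Q)^{0.51}$ over the admissible cells with $E(t_0;LD)\le E_*$. It is finite for our fixed $\phi$, because $|F_Q|\lesssim\|\de\phi\|_\infty^2r^2$ and $K(Q)\ge r$. Lemma \ref{add} without inner discs gives $\Theta(\eps_0)\lesssim1$. We shall find $\eps_1\in(0,\eps_0/8)$, independent of $\phi$, such that
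\begin{equation}\label{ind}
\Theta(E_*)\le\tfrac12\Theta(E_*)+C\big(1+\Theta(E_*-\eps_1)\big)\qquad\text{for }\eps_0<E_*\le\Lambda .
\end{equation}
This bounds $\Theta(\Lambda)$ in a bounded number of steps. Since $|F_Q|\lesssim1$, only cells with small $K(Q)$ need to be considered.

Call a cell \emph{concentrated} if, at time $t_0$, some disc $B_{r/L^4}(x')\subset LD$ has energy at least $E_*-\eps_1$. We use repeatedly that, for every integer $q$, the function $\eta_Q$ is a convex combination of tent functions belonging to cells of radius $r/q$, with intervals contained in $I_Q$.

\smallskip
\emph{Step 1: cells which are not concentrated.} We claim that an admissible cell which is not concentrated satisfies
\begin{equation}\label{split}
|F_Q|\lesssim\big(1+\Theta(E_*-\eps_1)\big)K(Q)^{0.51}.
\end{equation}
Rescale so that $D=B_1$. Let $\nu$ be any measure of mass at most $\Lambda$ on $\overline{B_1}$, and let $x_a$ be its atoms of mass at least $\eps_0/4$ in $\overline{B_{1/4}}$. For a large integer $q\ge4L^5$ the discs $D_a=B_{1/q}(x_a)$ have disjoint closed doubles, and $\nu(\overline{A_{D_a}(2L)})<\eps_0/4$. For $s$ much smaller than $1/q$ we also have $\nu(\overline{B_{2L_0s}(x)})<\eps_0/2$ for all $x\in\overline{B_{1/4}}\setminus\bigcup D_a$. These inequalities persist in a weak neighbourhood of $\nu$. By compactness, finitely many choices of $(x_a,q,s)$ serve all such measures.

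Apply this to the energy measure at time $t_0$. If $K(Q)$ is small, then \eqref{slow} and admissibility show that Lemma \ref{add} applies at every $t\in I_Q$, and that the cells $(t,D_a)$ are admissible. Since $Q$ is not concentrated, $E(t;LD_a)\le E_*-\eps_1$. Integrating Lemma \ref{add} against $\eta_Q$ gives \eqref{split}.

\smallskip
\emph{Step 2: a random sequence of cells.} Let $Q$ be admissible and concentrated, with $E(t_0;LD)\le E_*$. Fix a disc $B_{r/L^4}(x')$ as in the definition. Admissibility forces $|x'-x_0|\le2r/L$. For all $t\in I_Q$,
\begin{equation}\label{conc}
E(t;B_{2r/L^4}(x'))\ge E_*-\eps_1,\qquad E\big(t;\tfrac L2D\setminus B_{2r/L^4}(x')\big)\le\eps_1 .
\end{equation}
Put $D'=B_{r/4}(x')$, and write $\eta_Q=\sum w_a\eta_{Q_a}$ with $Q_a=(t_a,D')$. The \emph{successor} of $Q$ is $Q_a$ with probability $w_a$. By \eqref{conc} it is admissible, and $E(t_a;LD')\le E_*$.

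Now let $Q_0$ be any cell in the definition of $\Theta(E_*)$, and put $K(Q_0)=\delta^2$. Let $M$ be a large constant, and assume $\delta\le\delta_0(M)$. Dependence of constants on $M$ will be indicated, and none of them depends on $\eps_1$. Form successors $Q_j=(t_j,D_j)$, $D_j=B_{r_j}(x_j)$, $I_j=I_{Q_j}$. Stop at the first index $J$ for which $Q_J$ is not concentrated or $K(Q_J)>M\delta^2$. The index $J$ is bounded because $\phi$ is smooth, and $K(Q_j)\lesssim M\delta^2$ for all $j\le J$.

Each possible value of $t_j$ has probability $O(4^{-j})$. So for every function $g\ge0$,
\begin{equation}\label{avg}
\EE\Big[1_{j\le J}\fint_{I_j}g\Big]\lesssim\fint_{I_0}g .
\end{equation}
Moreover $\EE\,\eta_{Q_J}=\eta_{Q_0}$. If $K(Q_J)>M\delta^2$, then the maximal function of $1_{|t-t_0|<2r_0}\int_{2D_0}|\phi_t|^2$ is $\gtrsim M\delta^2$ on $I_J$. The weak type inequality therefore gives
\begin{equation}\label{prob}
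\mathbb P\big(K(Q_J)>M\delta^2\big)\lesssim M^{-1}.
\end{equation}

\smallskip
\emph{Step 3: estimates along the sequence.} For $1\le j\le J$ put
\[
e_j^2=\sup_{t\in I_j}E(t;A_{D_j}(16)),\qquad k_j=k(Q_j).
\]
By \eqref{conc}, $|x_{j+1}-x_j|\le12r_j/L^4$ for $1\le j<J$, so the annuli $A_{D_j}(32)$ are almost concentric. They have bounded overlap, lie in $\frac L2D_0$, and avoid a disc which has energy at least $E_*-\eps_1$ at time $t_J$. Since $e_j^2\le E(t_J;A_{D_j}(32))$,
\begin{equation}\label{sume}
\sum e_j^2\lesssim\eps_1 .
\end{equation}

Define
\[
b_j(t)=\sup_xr_j^{-\frac13}\|\phi_t(t)\|_{L^{3/2}(B_{2r_j}(x)\cap2D_0)},
\]
and define $o_j(t)$ in the same way with $\D\phi$ in place of $\phi_t$. Then
\begin{equation}\label{sumk}
\sum_j\fint_{I_0}b_j^2\lesssim\delta^2,\qquad\sum_j\fint_{I_0}o_j^2\lesssim1,\qquad\EE\sum_jk_j^2\lesssim\delta^2 .
\end{equation}
The first two bounds are \eqref{hardy}. For the third, suppose that $t\in I_j$ and $x\in A_{D_j}(L/2)$ for some realisation of the sequence. By \eqref{conc}, the annulus $x+A_{r_j}(2L)$ then has energy at least $\eps_0/2$ at time $t$. For given $(t,x)$ this happens for $O(1)$ values of $j$. Now use \eqref{avg} and the first bound.

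Apply Lemma \ref{three} with $\lambda=16$ and $t_1=t_J$, and let $\ell=\lceil\log_4L\rceil$. Since $L$ is large, we obtain
\[
e_j\le\tfrac12\max_{|i-j|\le\ell}e_i+C(|F_{Q_j}|+k_j)\qquad(\ell<j\le J-\ell).
\]
With $\beta=2^{-1/\ell}$, iteration gives
\begin{equation}\label{decay}
e_j\lesssim\sum_{i=1}^J\beta^{|i-j|}(|F_{Q_i}|+k_i)+\beta^j+\beta^{J-j}.
\end{equation}
By \eqref{crude} the sum is $O_M(\delta^{0.55})$. Hence $e_j\le\delta^{0.52}$ whenever $j$ and $J-j$ both exceed $C|\log\delta|$.

By \eqref{sumk} we can fix a non-random integer $j_0\in[\delta^{-0.05},2\delta^{-0.05}]$ with $\fint_{I_0}b_{j_0}^2\lesssim\delta^{2.05}$. Call an index $j$ \emph{deep} if $j_0\le j<J$ and $e_i\le\delta^{0.52}$ for all $j_0\le i\le j$. This depends only on $Q_0,\dots,Q_j$. By the preceding observation, all but $O(\delta^{-0.05})$ of the indices $j<J$ are deep.

Next we insert $|F_{Q_i}|\lesssim\Theta(E_*)(M\delta^2)^{0.51}$ into \eqref{decay}. The deep indices at which the last two terms of \eqref{decay} dominate contribute $O(\delta^{1.56}|\log\delta|)$ to $\sum e_j^3$. At the other deep indices we estimate one factor $e_j$ by the sum in \eqref{decay}. Using \eqref{sume}, \eqref{sumk} and the Cauchy--Schwarz inequality, we get
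\begin{equation}\label{cubic}
\EE\sum_{j\text{ deep}}e_j^3\lesssim\eps_1M^{0.51}\Theta(E_*)\delta^{1.02}+\delta^{1.52}.
\end{equation}

\smallskip
\emph{Step 4: transport of the vector field.} By \eqref{str} and the Poincar\'e inequality we can assign to $Q_j$, $j\ge1$, a point $p_j\in N$ with
\[
\fint_{I_j}\|\phi-p_j\|_{L^\infty(A_{D_j}(8))}+\sup_{I_j}r_j^{-\frac12}\|\phi-p_j\|_{L^4(A_{D_j}(8))}\lesssim e_j .
\]
In particular $|p_j-p_{j-1}|\lesssim e_j+e_{j-1}$ for $j\ge2$. Given $Y_{-1}=Y\in\g$ with $|Y|=1$, let $Y_j=\pi_{p_j}Y_{j-1}$ if $j$ is deep, and $Y_j=Y_{j-1}$ otherwise. The deep indices are consecutive, so \eqref{proj} and \eqref{sume} give $|Y_j|\lesssim1$.

All successors of $Q_j$ have the same disc. The conditional expectation of $F_{Q_{j+1}}$ is therefore $\int\eta_{Q_j}F(t,D_{j+1})dt$, and
\begin{equation}\label{tele}
F_{Q_0}Y=\EE\,F_{Q_J}Y_{J-1}+\EE\sum_{j<J}\mathcal R_j+\EE\sum_{j\text{ deep}}F_{Q_j}(Y_{j-1}-Y_j),
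\end{equation}
where $\mathcal R_j=\int\eta_{Q_j}\big(F(t,D_j)-F(t,D_{j+1})\big)Y_j\,dt$. We estimate the three terms in turn.

By \eqref{split} and \eqref{prob}, the first term has modulus at most
\[
\big(CM^{-0.49}\Theta(E_*)+C_M(1+\Theta(E_*-\eps_1))\big)\delta^{1.02}.
\]

Lemma \ref{add} gives $|\mathcal R_j|\lesssim_M\delta^{1.1}$ for every $j<J$. So the indices which are not deep contribute $O_M(\delta^{1.05})$ to the second term. If $j$ is deep, then $f_{Y_j}(p_j)=0$. Hence $f_{Y_j}\mathrm{vol}_N$ has a primitive which vanishes to second order at $p_j$. Integrating the two Jacobian terms by parts, we find
\[
|\mathcal R_j|\lesssim\fint_{I_j}\int_{A_{D_j}(8)}\big(|\phi-p_j||\de\phi|^2+r_j^{-1}|\phi-p_j|^2|\D\phi|\big)\lesssim e_j^3 .
\]

In the third term the field $Z_j=Y_{j-1}-Y_j$ vanishes at $p_j$. By the Sobolev--Poincar\'e inequality, $\|\phi(t)-p_j\|_{L^3(2D_j)}\lesssim r_j^{2/3}(o_j(t)+e_j)$. Thus \eqref{div} gives
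\[
|F_{Q_j}Z_j|\lesssim|Z_j|\Big(e_j^2+\fint_{I_j}b_j(o_j+e_j)\Big).
\]
For $j=j_0$ we have $|Z_j|\lesssim1$. By \eqref{avg} and the choice of $j_0$, this index contributes $O(\delta^{1.04}+\delta^{1.025})$. For deep $j>j_0$ we have $|Z_j|\lesssim e_j+e_{j-1}\le2\delta^{0.52}$. By \eqref{avg}, \eqref{sume} and \eqref{sumk}, these indices contribute at most a constant times $\EE\sum_{\text{deep}}e_j^3+\delta^{1.52}$.

Inserting these bounds and \eqref{cubic} into \eqref{tele}, we arrive at
\[
|F_{Q_0}|\,\delta^{-1.02}\le C\big(M^{-0.49}+\eps_1M^{0.51}\big)\Theta(E_*)+C_M\big(1+\Theta(E_*-\eps_1)\big).
\]
Choosing first $M$ large and then $\eps_1$ small proves \eqref{ind}.
\end{proof}

\section{The energy identity}
\begin{proof}[Proof of Theorem \ref{local}]
We use the coordinates $(t,y)$ with $y=x-vt$, and mostly omit the index $n$. Constants may now depend on $v$. Let $T$ be the stress-energy tensor of $\phi$. The density $e_X=T(X,\de_t)=\frac12(|X\phi|^2+|\D\phi|^2-|v\cdot\D\phi|^2)$ is comparable to $|\de\phi|^2$, and
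\begin{equation}\label{eX}
Xe_X=\dv\la X\phi,\D\phi+v\phi_t\ra .
\end{equation}
Write $\mu_t=e_X(t)\,dy$, and let $\mathcal M$ be the maximal operator in time. Choose positive numbers $\vartheta=\vartheta_n\to0$ with $\vartheta\ge\|X\phi\|_{L^2}^2$, and put $H=\vartheta^{-1/8}$. The set
\[
\mathcal S=\{t:\mathcal M(\|X\phi\|_{L^2_y}^2)(t)\le\vartheta^{1/2}\}
\]
has a complement of measure $O(\vartheta^{1/2})$. By \eqref{eX}, uniformly inside the domain,
\begin{equation}\label{persist}
\mu_{t'}(B_{2s}(y))\ge\mu_t(B_s(y))-o(1)\qquad\text{if }t\in\mathcal S,\ |t-t'|\le16Hs .
\end{equation}

For $t_n\in\mathcal S$ the appendix reduces the theorem to the following statement, in which $\eps_2>0$ depends only on $N$ and $v$. Let $a_n<b_n\to0$ and $|y_n|\le5/4$. Suppose that, for every fixed $R>1$,
\begin{equation}\label{isneck}
\begin{gathered}
\mu_{t_n}(B_{a_n/R}(y_n))\ge\eps_2\ \text{ for large }n,\\
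\sup_{a_n/R<r<Rb_n}\mu_{t_n}(y_n+A_r(2))\to0 .
\end{gathered}
\end{equation}
Then $\mu_{t_n}(B_{b_n}(y_n)\setminus B_{a_n}(y_n))\to0$. Such necks occur only if $N$ is $S^2$ or $\R P^2$, as we now assume. We prove the statement after two further restrictions on $t_n$.

\smallskip
\emph{Step 1: the kinetic energy near a neck.} Let $r_j=2^{-j}$ and $G=|X\phi|+H^{-1}|\D\phi|$, so that $\|G\|_{L^2}\to0$. Let $L'$ be a large constant, fixed in Step 3. Put $W_j(t)=\{y:\mu_t(y+A_{r_j}(2L'))\ge\eps_2/2\}$ and
\[
k_j(t_0)^2=\frac1{r_j}\int_{|t-t_0|<L'r_j}\Big[\int_{W_j(t)}G^2dy+\sup_y\Big(\frac1{r_j}\int_{B_{L'r_j}(y)}G\Big)^2\Big]dt .
\]
For fixed $t$ the sets $W_j(t)$ have bounded overlap. Together with \eqref{hardy} this gives
\begin{equation}\label{kgood}
\int\sum_jk_j(t_0)^2dt_0\lesssim\|G\|_{L^2}^2\to0 .
\end{equation}

\smallskip
\emph{Step 2: the kinetic energy in moving frames.} We use the multiplier of \cite{ST2}. For a vertex $z=(t_1,y_1)$ let $S_z$ be the scaling field centred at $z$, let $\tau$ be the Lorentzian distance from $z$, and let $X_0=S_z/\tau$. If $S_z\zeta=0$, then
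\begin{equation}\label{mor}
\de^\alpha\big(\zeta T_{\alpha\beta}X_0^\beta\big)=\frac\zeta\tau|X_0\phi|^2+\la\de^\alpha\zeta\,\de_\alpha\phi,X_0\phi\ra .
\end{equation}
With $c=(1-|v|)/4$, set
\[
\mathcal D_z(t)=\int_{|y-y_1|<c(t-t_1)}\Big|X\phi+\frac{y-y_1}{t-t_1}\cdot\D\phi\Big|^2dy .
\]
Let $\rho(z)$ be the least $s$ with $\mu_{t_1}(B_s(y_1))\ge\eps_2/2$. Take for $\zeta$ in \eqref{mor} the square of a cut-off in $(y-y_1)/(t-t_1)$. The Cauchy--Schwarz inequality gives
\[
\int_{H\rho(z)}^{1/4}\mathcal D_z(t_1+s)\frac{ds}s\lesssim1+\int_{H\rho(z)}^{1/4}\mu_{t_1+s}\big(B_{2cs}(y_1)\setminus B_{cs}(y_1)\big)\frac{ds}s .
\]
Integrate this with respect to the measure $dm(z)=d\mu_{t_1}(y_1)\,dt_1$, restricted to $t_1\in\mathcal S$, $|t_1|,|y_1|\le3/2$ and $H\rho(z)<1/4$. Suppose that $(t,y)$ contributes on the right for some $z$ and $s=t-t_1$. Then \eqref{persist} shows that $\mu_t(B_{3cs}(y)\setminus B_{cs/2}(y))\ge\eps_2/4$. For fixed $(t,y)$, the set of such $s$ has bounded measure with respect to $ds/s$. Hence
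\begin{equation}\label{carl}
\iint_{H\rho(z)}^{1/4}\mathcal D_z(t_1+s)\frac{ds}s\,dm(z)\lesssim1 .
\end{equation}

For $R_i=2^{-i}\le1/16$ let $\mathcal D_{z,i}$ be the restriction of $\mathcal D_z$ to $t-t_1\in[R_i/2,4R_i]$, and put
\[
g_i(t_0)=\frac1{R_i}\int_{\{R_i\le t_0-t_1\le2R_i,\ 2H\rho(z)\le R_i\}}\min\big(1,\mathcal M\mathcal D_{z,i}(t_0)\big)^{1.01}dm(z).
\]
The weak type inequality implies $\int\min(1,\mathcal Mf)^{1.01}\lesssim\int|f|$. So \eqref{carl} gives $\int\sum_ig_i\,dt_0\lesssim1$.

We let $\mathcal T_n$ consist of those $t_0\in\mathcal S\cap(-1,1)$ for which
\[
\mathcal M1_{\mathcal S^c}(t_0)<\tfrac18,\qquad\sum_jk_j(t_0)^2\le\|G\|_{L^2},\qquad\sum_ig_i(t_0)\le C/\eta .
\]
For a suitable $C$ and large $n$, its measure is at least $2-\eta$.

\smallskip
\emph{Step 3: summation over a neck.} Let $t_0=t_n\in\mathcal T_n$ and $y_0=y_n$, and assume \eqref{isneck}. Fix $j$ with $a_n/2\le r_j\le2b_n$, and put $i=\lfloor j/3\rfloor$ and $R=R_i$.

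At least half of the times $t_1\in[t_0-2R,t_0-R]$ lie in $\mathcal S$. For each of them \eqref{persist} gives $\mu_{t_1}(B_{R/(4H)}(y_0))\ge\eps_2/2$, and every $y_1$ in this disc has $2H\rho(t_1,y_1)\le R$. So one of these vertices $z$ satisfies
\[
\min(1,\mathcal M\mathcal D_{z,i}(t_0))^{1.01}\lesssim g_i(t_0).
\]
Let $X'=X+w\cdot\D$ with $w=(y_0-y_1)/(t_0-t_1)$. Then $|w|\le1/H$, so $|X'\phi|\le G$. On $C_{R^2}(t_0,y_0)$ the field $X'$ differs by $O(R)$ from the field in the definition of $\mathcal D_z$.

Pass to the Lorentz frame centred at $(t_0,y_0)$ in which $X'$ is parallel to the time axis, and take a small multiple of $R^2$ as the unit of length. The energy bound changes by a bounded factor. Since $r_j\le R^3$, the quantity $K$ at the scale $r_j$ satisfies
\[
K\lesssim g_i(t_0)^{1/1.01}+R .
\]

We apply Theorem \ref{neck} in this frame, and must compare its time slice with ours. Both are space-like planes through $(t_0,y_0)$, and on the new slice the distance from the origin is comparable to $|y-y_0|$. Take $L'=C(v)L$. Because $|w|\to0$, the space-time annulus in Theorem \ref{neck} lies in
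\[
\{|t-t_0|<L'r_j,\ y\in y_0+A_{r_j}(L'/2)\}.
\]
By \eqref{isneck} and \eqref{persist}, $y_0+A_{r_j}(L')\subset W_j(t)$ for these $t$. So the last two terms in Theorem \ref{neck} are $O(k_j(t_0))$. Next, let $\zeta(y)$ be a cut-off in $y_0+A_{r_j}(L')$. Integrate \eqref{eX} against $\zeta^2$ over the planes which interpolate linearly between the two slices. By the Cauchy--Schwarz inequality, the square roots of the two $\zeta^2$-weighted energies differ by $O(k_j(t_0))$.

Put $e_j^2=\mu_{t_0}(y_0+A_{r_j}(2))$ and $\kappa=0.51/1.01>\frac12$. For $\lambda=\lambda(v)$ and large $n$, Theorem \ref{neck} now gives
\[
e_j\le C_0L^{-\frac12}\Big(\sum_{|l-j|\le\log_2L'+1}e_l^2\Big)^{\frac12}+Ck_j(t_0)+C\big(g_i(t_0)+R_i\big)^\kappa ,
\]
where $C_0$ depends only on $v$. Let $\bar e$ be the largest of all the $e_l$ that occur here as $j$ runs over the neck. By \eqref{isneck}, $\bar e\to0$. Since $e_j\le\bar e$, the last term may be replaced by its minimum with $\bar e$. Fix $L$ so large that $C_0^2L^{-1}\log L'$ is small. Squaring, summing over $j$ and absorbing, we obtain
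\[
\sum_je_j^2\lesssim\bar e^{\,2}+\sum_jk_j(t_0)^2+\bar e^{\,2-1/\kappa}\sum_i\big(g_i(t_0)+R_i\big)\to0 .
\]
Thus the neck carries no energy in the limit.
\end{proof}

\section{The equation in a light cone}
\begin{proof}[Proof of Theorem \ref{main}]
Let $S$ be the scaling field centred at the origin. By the Morawetz estimate of Sterbenz and Tataru \cite{ST2}, which holds for every closed target, there are $s_n\to0$, respectively $s_n\to\infty$, such that $\phi_n=\phi(s_n\,\cdot)$ satisfies $S\phi_n\to0$ in $L^2_{loc}(\{|x|<t\})$. We pass to subsequences without further comment.

By \eqref{mor}, the images of the measures $T(X_0,\de_t)\,dx$ under $x\mapsto x/t$ converge on $B_1$ to a measure $\nu$ which does not depend on $t$. The convergence is uniform for $t\in[\frac12,2]$. The density $T(X_0,\de_t)$ is locally comparable to $|\de\phi_n|^2$.

At $t=1$ there are only finitely many points $v\in B_1$ at which the energy concentrates by $\eps_*/2$ or more. Near $(1,x)$, for any other $x\in B_1$, Theorem \ref{small}(b) shows that $\phi_n$ converges strongly. The limit is self-similar, and it is constant, as in \cite{ST2}. Indeed, its energy through the unit hyperboloid is finite. After removal of the point singularities \cite{H,SU} it is therefore a harmonic map of the Poincar\'e disc with finite Dirichlet energy and constant boundary values, and such a map is constant \cite{Le,Q}.

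Hence $\nu$ is supported on finitely many points $v$. For each of them, $(\de_t+v\cdot\D)\phi_n\to0$ in $L^2$ on a small tube around the ray $x=vt$ near $t=1$. We choose disjoint tubes of equal size, rescale them, and apply Theorem \ref{local} to each. If $\eta$ is small, the sets of good times have a common element $t_n'$. The profiles $\omega_0$ are constant, and all bubbles approach the rays. At time $t_n'$ the energy outside the tubes tends to zero locally in the open cone. The times $t_n=s_nt_n'$ have the required properties.
\end{proof}

\appendix
\section{Bubbles and necks}
We recall the construction used in Section 5. It is the usual one, see \cite{DT} or the appendix of \cite{LS}.

Let $t_n\in\mathcal S$. By the definition of $\mathcal S$ we have $\|X\phi_n(t_n)\|_{L^2}\to0$, and $X\phi_n\to0$ in $L^2_{loc}$ after any blow-up about points of the slice $t=t_n$. Choose $\eps_2>0$ so small that every $v$-soliton has $e_X$-energy at least $2\eps_2$, and that Theorem \ref{small}(b) applies wherever the $e_X$-energy is less than $2\eps_2$.

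The sequence itself, and each blow-up of it, then has a subsequence converging in $H^1_{loc}$ away from finitely many points $y$. Each of these points carries an atom of mass at least $2\eps_2$. The limit extends to a $v$-profile by \cite{H,SU}. By \eqref{eX} the local energies converge on the central time slice, so the convergence is strong on that slice as well. We call $\omega_0$ the limit of the unscaled sequence.

Consider an atom of mass $m$. In a small fixed neighbourhood of it choose a disc $B_{\lambda_n}(y_n)$ of least radius with $\mu_{t_n}$-mass $m-\eps_2$, and blow it up to unit size. The limit consists of a $v$-profile on $\R^2$, possibly constant, and finitely many atoms. By minimality each new atom has mass at most $m-\eps_2$.

Now choose $a_n$ and $b_n$ with $a_n/\lambda_n\to\infty$ and $b_n\to0$ sufficiently slowly. The annulus $B_{b_n}(y_n)\setminus B_{a_n}(y_n)$ then carries, asymptotically, exactly the part of $m$ not seen by the blow-up. This part is at most $\eps_2$. Every blow-up inside the annulus therefore converges strongly to a constant, which proves \eqref{isneck}.

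We repeat the construction at each new atom. Since the masses drop by $\eps_2$, it ends after finitely many steps. The last profile on each branch is non-constant, so there are no atoms at all if $N$ carries no harmonic sphere. The non-constant profiles found in this way are the solitons $\omega_j$, and their parameters satisfy \eqref{orth}.

If the energy of every neck tends to zero, then the limit of $\mu_{t_n}(B_1)$ is accounted for by $\omega_0$ and the solitons. The rescaled profiles are asymptotically orthogonal by \eqref{orth}, and each $\omega_j$ is the weak limit of the corresponding blow-up. Expanding the square gives the strong convergence asserted in Theorem \ref{local}.

\end{document}
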